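\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sn}{\mathcal S}
\newcommand{\val}{\mathrm v}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Lossless estimates for orthonormal systems on tori]{Lossless estimates for orthonormal systems on tori: eigenfunctions and Schr\"odinger waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a weak $L^3$ estimate, with no loss in the frequency, for the mean-free density of an orthonormal system on $\T^2$ whose frequencies lie on a circle or on the parabola. For the circle it gives $\|u\|_{L^r}\lesssim_r\|u\|_{L^2}$ for all Laplace eigenfunctions and all $r<6$, beyond the exponent $r=4$ of Cooke and Zygmund. For the parabola it determines the exact range of the renormalised orthonormal $L^p_{t,x}$ Strichartz estimates on $\T$, and it extends the weak $L^6$ theorem of Deng--Fan--Guo--Guo--Luo \cite{DFGGL} from one function to systems. The proof combines the Lorentz-space interpolation scheme of Ji--Xu--Zhang \cite{JXZ} with a $3$-adic high--low argument in which the pruning is done by spectral projections.
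\end{abstract}

\tableofcontents

\section{Introduction}

Let $\T=\mathbb R/\Z$ and $e(y)=e^{2\pi iy}$. For a finite set $\Sigma\subset\Z^2$, let $L^2_\Sigma\subset L^2(\T^2)$ be the span of the characters $e(a\cdot z)$, $a\in\Sigma$. We are interested in the circles and the parabola,
\[
\mathcal C_\lambda=\{a\in\Z^2:|a|^2=\lambda\},\qquad \mathcal P_N=\{(k,k^2):k\in\Z,\ |k|\le N\}.
\]
For $\Sigma=\mathcal C_\lambda$, the space $L^2_\Sigma$ is an eigenspace of the Laplacian. For $\Sigma=\mathcal P_N$ and $z=(x,t)$, it consists of the Schr\"odinger waves
\[
U(t)f(x)=\sum_k\hat f(k)\,e(kx+k^2t)
\]
with $\hat f$ supported in $[-N,N]$. We study the inequality
\begin{equation}\label{eq:strong}
\Big\|\sum_j\nu_j\big(|u_j|^2-1\big)\Big\|_{L^p(\T^2)}\lesssim\|\nu\|_{\ell^\beta}
\end{equation}
for orthonormal systems $(u_j)_j$ in $L^2_\Sigma$ and complex sequences $\nu$, together with its Lorentz endpoint
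\begin{equation}\label{eq:weak}
\Big\|\sum_j\nu_j\big(|u_j|^2-1\big)\Big\|_{L^{3,\infty}(\T^2)}\lesssim\|\nu\|_{\ell^{3/2,1}}.
\end{equation}
The aim is a constant independent of $\lambda$ or $N$. For a single function, subtracting $1$ changes nothing. For a system it is essential, since the mean $\sum_j\nu_j$ alone would force $\beta=1$.

We shall also use mixed norms. The exponents below refer to the density, so they are half of those in \cite{JXZ}.

\begin{defi}
For $1\le q\le p<\infty$, put
\[
2s(p,q)=1-\frac2p-\frac1q,\qquad \frac1{\beta(p,q)}=\frac1p+\frac1q.
\]
The pair $(p,q)$ is \emph{sharp admissible} if $s(p,q)=0$, and \emph{non-sharp admissible} if $s(p,q)>0$.
\end{defi}

\noindent\textbf{Notations.} Implicit constants depend only on the exponents. We put $\|F\|_{3,\infty}=\sup_{\alpha>0}\alpha\,|\{|F|>\alpha\}|^{1/3}$. The Schatten norm $\|T\|_{\mathfrak S^\beta}$ is the $\ell^\beta$ norm of the singular values $s_1(T)\ge s_2(T)\ge\cdots$, and $\|T\|=s_1(T)$. We write $\val$ for the $3$-adic valuation on $\Q$, and $\OO=\{y\in\Q:\val(y)\ge0\}$.

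\subsection{Some known results}
The classical uniform bound for eigenfunctions is the following.

\begin{thm}[Cooke \cite{Coo}, Zygmund \cite{Zyg}]
For all $\lambda$ and $u\in L^2_{\mathcal C_\lambda}$, we have $\|u\|_{L^4}\lesssim\|u\|_{L^2}$.
\end{thm}

Such a bound is conjectured for every finite exponent; see Bourgain \cite{Bou93a}. The divisor bound gives it with a loss of $\lambda^\eps$, but we are not aware of an earlier uniform bound for any exponent larger than $4$. A related quantity, which arises in the work of Krishnapur--Kurlberg--Wigman \cite{KKW}, is the number of solutions of $a_1+\dots+a_6=0$ in $\mathcal C_\lambda$. With $R=\#\mathcal C_\lambda$, Bombieri--Bourgain \cite{BB} bounded it by $O(R^{7/2})$, and Cushman--Demeter--Wu \cite{CDW} by $O(R^{3+\eps})$.\footnote{The recent preprints \cite{CDW} and \cite{HR} are quoted from memory. No proof below depends on them.}

For the parabola, Bourgain \cite{Bou93b} proved the $L^6$ estimate with a loss of $N^\eps$, and showed that a loss of $(\log N)^{1/6}$ is unavoidable. Guth--Maldague--Wang \cite{GMW} reduced the loss to a power of $\log N$, and Guo--Li--Yung \cite{GLY} lowered that power. The single-function problem was settled recently.

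\begin{thm}[Deng--Fan--Guo--Guo--Luo \cite{DFGGL}]\label{thm:DFGGL}
For all $N$ and $u\in L^2_{\mathcal P_N}$, we have $\|u\|_{L^{6,\infty}}\lesssim\|u\|_{L^2}$.
\end{thm}

Strichartz estimates for orthonormal systems originate with Frank--Lewin--Lieb--Seiringer \cite{FLLS} and Frank--Sabin \cite{FS}. On the real line, the optimal exponent for $p=3$ is $\beta=3/2$. On tori, the full density $\sum_j\nu_j|u_j|^2$ was studied by Nakamura \cite{Nak} and Wang--Zhang--Zhang \cite{WZZ}. Hadama--Rout \cite{HR} considered the mean-free, or renormalised, density on $\T$ in connection with nonlinear Schr\"odinger systems. They proved \eqref{eq:strong} for $p=\beta=2$ and obtained partial results for $p=3$, where the optimal range was left open. Interpolating the case $p=\beta=2$ with Theorem \ref{thm:DFGGL} gives \eqref{eq:strong} for $2<p<3$ and $\frac1\beta>2-\frac3p$. In this range $\beta$ tends to $1$ as $p\to3$.

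Our starting point is the work of Ji--Xu--Zhang \cite{JXZ} on the full density on compact manifolds, which builds on \cite{BHLNS,BLN}. They interpolate an estimate on the sharp line with a Bessel or Lieb--Sobolev bound \cite{Lieb}, obtain a Lorentz-space inequality, and upgrade it by real interpolation. They also sum the frequency pieces without loss by using neighbouring exponents. We apply this scheme to \eqref{eq:strong}. The input that it needs on the sharp line is \eqref{eq:weak}, and proving this is our main task.

\subsection{Main new results}

\begin{thm}[Eigenfunctions]\label{thm:eig}
Let $\Sigma=\mathcal C_\lambda$. Then \eqref{eq:weak} holds, and \eqref{eq:strong} holds for $2\le p<3$ and $\beta=p'$, with constants independent of $\lambda$. In particular, every Laplace eigenfunction $u$ on $\T^2$ satisfies
\[
\|u\|_{L^{6,\infty}}\lesssim\|u\|_{L^2},\qquad \|u\|_{L^r}\lesssim_r\|u\|_{L^2}\quad(2\le r<6).
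\]
\end{thm}

\begin{rem}
Since $\|u\|_{L^\infty}\le R^{1/2}\|u\|_{L^2}$, integrating the weak bound gives $\|u\|_{L^6}^6\lesssim(\log R)\|u\|_{L^2}^6$ for $\lambda\ge1$. Hence $a_1+\dots+a_6=0$ has $O(R^3\log R)$ solutions in $\mathcal C_\lambda$. We do not obtain a uniform $L^r$ bound for $r\ge6$, and we do not claim that $\beta=p'$ is optimal for eigenfunctions.
\end{rem}

For the parabola the answer is complete.

\begin{thm}[Schr\"odinger]\label{thm:sch}
Let $\Sigma=\mathcal P_N$. Then \eqref{eq:weak} holds with a constant independent of $N$. Moreover, let $1\le p,\beta\le\infty$ and $\sigma\in\mathbb R$. The estimate
\begin{equation}\label{eq:loc}
\Big\|\sum_j\nu_j\big(|u_j|^2-1\big)\Big\|_{L^p(\T^2)}\lesssim N^\sigma\|\nu\|_{\ell^\beta}
\end{equation}
holds for all $N\ge1$, all orthonormal systems in $L^2_{\mathcal P_N}$ and all $\nu$ if and only if
\begin{equation}\label{eq:range}
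\sigma\ge\max\Big\{0,\ 1-\frac3p,\ \frac12-\frac1\beta,\ 1-\frac1p-\frac1\beta\Big\}\quad\text{and}\quad(p,\sigma)\ne(3,0).
\end{equation}
\end{thm}

\begin{rem}
For $2\le p<3$, the lossless estimate therefore holds exactly when $\beta\le p'$. For $p=3$, the Euclidean exponent $\beta=3/2$ is reached with an arbitrarily small power loss. For $p>3$, the scale-invariant estimate holds exactly when $\beta\le p/2$.
\end{rem}

\begin{thm}[The non-sharp region]\label{thm:nonsharp}
Let $(p,q)$ be non-sharp admissible and $s=s(p,q)$. Consider the estimate
\begin{equation}\label{eq:global}
\Big\|\sum_j\nu_j\big(|U(t)f_j|^2-\|f_j\|_{L^2}^2\big)\Big\|_{L^p_tL^q_x(\T^2)}\lesssim\|\nu\|_{\ell^\beta}
\end{equation}
for all orthonormal systems $(f_j)_j$ in $H^s(\T)$, where $\beta\ge1$.\\
{\rm(I)} If $q<p$, it holds if and only if $\beta\le\beta(p,q)$.\\
{\rm(II)} If $q=p$, it holds for $\beta<p/2$ and fails for $\beta>p/2$.
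\end{thm}

The case $\beta=p/2$ in (II) is not decided here, although its frequency-localized form is part of Theorem \ref{thm:sch}.

\begin{rem}
The proof of \eqref{eq:weak} uses several known ideas: the high--low method of \cite{GMW}, residue classes as frequency caps as in \cite{GLY}, and the broad--narrow decomposition of Bourgain--Guth \cite{BG}. In place of pruning wave packets, we remove the large eigenvalues of the diagonal blocks of the density matrix. This is Cuculescu's construction \cite{Cuc}, used as in the noncommutative Calder\'on--Zygmund decomposition \cite{Par}, and it produces the gain in the number of functions. Theorem \ref{thm:DFGGL} is the one-function case of \eqref{eq:weak} for the parabola. It is not used below, and we claim no novelty for that case or for its proof.
\end{rem}

\subsection{Structure of the paper}
Section \ref{sec:weak} proves the weak Lorentz estimate for a class of frequency sets that covers both curves. Section \ref{sec:main} deduces Theorems \ref{thm:eig} and \ref{thm:sch} by interpolation. Section \ref{sec:nonsharp} treats the non-sharp region, and Appendix \ref{app:nec} contains the examples showing necessity.

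\section{Proof of the weak Lorentz estimate}\label{sec:weak}

\subsection{Densities and arcs}
For a matrix $\gamma=(\gamma_{ab})_{a,b\in\Sigma}$, define
\[
\rho[\gamma](z)=\sum_{a,b\in\Sigma}\gamma_{ab}\,e((a-b)\cdot z),\qquad\rho^\circ[\gamma]=\rho[\gamma]-\Tr\gamma.
\]
If $\gamma_{ab}=\sum_j\nu_j\hat u_j(a)\overline{\hat u_j(b)}$, then $\rho^\circ[\gamma]$ is the function in \eqref{eq:strong}. Let $\Sn(n)$ be the set of matrices with $0\le\gamma\le1$ and $\Tr\gamma\le n$, where $n>0$ is real.

For $E\subset\Sigma$, let $P_E$ be the coordinate projection and $\gamma_E=P_E\gamma P_E$. When $\gamma$ is fixed, we write $\rho_E=\rho[\gamma_E]$, $\rho_E^\circ=\rho^\circ[\gamma_E]$ and $n_E=\Tr\gamma_E$. With $v_z=(e(-a\cdot z))_{a\in\Sigma}$ we have $\rho[\gamma](z)=\langle\gamma v_z,v_z\rangle$. So $\rho[\gamma]$ is monotone in $\gamma$. For $\gamma\ge0$ we have $\rho_E^{1/2}=\|\gamma^{1/2}P_Ev_z\|$, and hence
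\begin{equation}\label{eq:tri}
\rho_{E\cup E'}^{1/2}\le\rho_E^{1/2}+\rho_{E'}^{1/2}\qquad(E\cap E'=\emptyset).
\end{equation}

\begin{defi}
A finite set $\Sigma\subset\Z^2$ is an \emph{arc} if there are independent linear forms $X,Y:\Q^2\to\Q$ such that $X$ is injective on $\Sigma$ and the slopes $\mu(a,b)=Y(a-b)/X(a-b)$ satisfy
\[
\frac{\mu(a,b)-\mu(b,c)}{X(a-c)}\in1+3\OO\qquad\text{for all distinct }a,b,c\in\Sigma.
\]
\end{defi}

For example, $\mathcal P_N$ is an arc with the two coordinate forms, since the quotient equals $1$. The goal of this section is the following.

\begin{thm}\label{thm:arc}
There is an absolute constant $C$ such that, for every arc $\Sigma$ and every $\gamma\in\Sn(n)$,
\[
\|\rho^\circ[\gamma]\|_{3,\infty}\le Cn^{2/3}.
\]
\end{thm}

We begin with the geometry. If $a\ne b$ and $a'\ne b'$ belong to an arc, then
\begin{equation}\label{eq:slope}
\mu(a,b)-\mu(a',b')=wX(a-a')+w'X(b-b')\quad\text{for some }w,w'\in1+3\OO.
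\end{equation}
Indeed, if $a'\ne b$, insert $\mu(a',b)$ and use the definition twice. If $a'=b$, the left side is $wX(a-b')$, and we take $w'=w$.

The definition is stable under passing to subsets, translating $\Sigma$, and replacing $(X,Y)$ by $(3^iX,3^{2i}(Y-cX))$ with $i\in\Z$ and $c\in\Q$. We may thus assume $X(\Sigma)\subset\OO$. By \eqref{eq:slope}, a suitable $c$ then puts all slopes in $\OO$. We assume this \emph{normalization} from now on.

A \emph{cap of depth} $j\ge0$ is a coset of $3^j\OO$ in $\OO$. It has three \emph{children} of depth $j+1$. When a cap $\theta$ is used as a subset of $\Sigma$, it stands for $\{a\in\Sigma:X(a)\in\theta\}$.

\begin{lem}\label{lem:geo}
Let $a\ne b$ and $a'\ne b'$ be points of an arc.
\begin{itemize}
\item[(i)] If $a-b=a'-b'$, then $a=a'$.
\item[(ii)] If all four points lie in a cap of depth $i$, then $\val(\mu(a,b)-\mu(a',b'))\ge i$.
\item[(iii)] Equality holds in {\rm(ii)} if $a,b$ lie in one child of that cap and $a',b'$ in another.
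\end{itemize}
\end{lem}

\begin{proof}
In (i), \eqref{eq:slope} gives $(w+w')X(a-a')=0$, and $w+w'\equiv2\pmod 3$. Part (ii) is immediate from \eqref{eq:slope}. In (iii), $X(a-a')$ has valuation $i$ and is congruent to $X(b-b')$ modulo $3^{i+1}$. So the right side of \eqref{eq:slope} is congruent to $2X(a-a')$ modulo $3^{i+1}$.
\end{proof}

By (i) and Plancherel's theorem,
\begin{equation}\label{eq:L2}
\|\rho^\circ[\gamma]\|_{L^2}^2=\sum_{a\ne b}|\gamma_{ab}|^2.
\end{equation}
The right side is at most $n$ when $\gamma\in\Sn(n)$.

Put $\D_j\gamma=\sum_\theta\gamma_\theta$, the sum being over the caps of depth $j$. By Cauchy--Schwarz,
\begin{equation}\label{eq:regular}
\D_j\gamma\le3\,\D_{j+1}\gamma\qquad(\gamma\ge0).
\end{equation}
Let $\E_j$ be the Fourier projection onto the subgroup
\[
H_j=\{\zeta\in\Z^2:X(\zeta),Y(\zeta)\in3^j\OO\}.
\]
It is the conditional expectation onto the $\sigma$-algebra $\mathcal F_j$ of sets invariant under translation by the annihilator of $H_j$. These $\sigma$-algebras decrease with $j$. As the slopes lie in $\OO$, we have $a-b\in H_j$ exactly when $a$ and $b$ lie in the same cap of depth $j$. Therefore
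\begin{equation}\label{eq:cond}
\E_j\,\rho[\gamma]=\rho[\D_j\gamma].
\end{equation}

\begin{lem}[Transversality]\label{lem:trans}
Let $I\ne I'$ be caps of depth $1$. For any matrix $\gamma$ and any $j\ge1$,
\[
\E_j\big(\rho[\gamma_I]\,\rho[\gamma_{I'}]\big)=\rho[\D_j\gamma_I]\,\rho[\D_j\gamma_{I'}].
\]
\end{lem}

\begin{proof}
Let $a,b\in I$ and $a',b'\in I'$. We must show that $\zeta=(a-b)+(a'-b')$ lies in $H_j$ only if both summands do. This is clear if one of them vanishes. Otherwise put $d=X(a-b)$ and $d'=X(a'-b')$. Then
\[
X(\zeta)=d+d',\qquad Y(\zeta)=\mu d+\mu'd',
\]
where $\mu,\mu'\in\OO$ and $\val(\mu-\mu')=0$ by Lemma \ref{lem:geo}(iii). This linear system is invertible over $\OO$, so $\zeta\in H_j$ forces $d,d'\in3^j\OO$.
\end{proof}

\subsection{Spectral pruning and a bilinear estimate}
Fix $J\ge2$ so large that every cap of depth $J$ contains at most one point of $\Sigma$.

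\begin{lem}[Spectral pruning]\label{lem:prune}
Let $\gamma\in\Sn(n)$ and $\kappa>0$. There are nonnegative matrices $\gamma_j$ and $\Gamma_j$, $1\le j\le J$, such that
\begin{itemize}
\item[(i)] $\Gamma_j=\D_j\Gamma_1$ and $\Tr\Gamma_1=\Tr\gamma$;
\item[(ii)] $\D_j\gamma_j\le\Gamma_j$ and $\gamma\le2\gamma_j+2\kappa^{-1}\Gamma_j$;
\item[(iii)] $\|\rho^\circ[\Gamma_1]\|_{L^2}^2\le3\kappa n$.
\end{itemize}
\end{lem}

\begin{proof}
Start from $Q_J=1$, and define for $j=J,J-1,\dots,1$
\[
\gamma_j=Q_j\gamma Q_j,\qquad B_j=\D_j\gamma_j,\qquad\Pi_j=\mathbf 1_{(\kappa,\infty)}(B_j),\qquad Q_{j-1}=Q_j-\Pi_j.
\]
Suppose that $Q_j$ is an orthogonal projection commuting with $P_\theta$ for all caps $\theta$ of depth $j$. Then $B_j=Q_j(\D_j\gamma)Q_j$, so $\Pi_j\le Q_j$, and $\Pi_j$ commutes with the same $P_\theta$. Hence $Q_{j-1}$ is an orthogonal projection commuting with $P_\theta$ for all caps of depth at most $j$, and the induction continues. In particular, the $\Pi_j$ are mutually orthogonal.

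Let $h_j=\Pi_jB_j$. Then $h_j\ge\kappa\Pi_j$ and $\D_ih_j=h_j$ for $i\le j$. For $j\ge2$,
\begin{equation}\label{eq:step}
\D_jB_{j-1}=\D_j\gamma_{j-1}=B_j-h_j\le\kappa.
\end{equation}
By \eqref{eq:regular}, it follows that $B_j\le3\kappa$ for all $j<J$. Define
\[
\Gamma_j=B_j+\sum_{i>j}h_i.
\]
Then \eqref{eq:step} gives $\D_j\Gamma_{j-1}=\Gamma_j$. Since $\Gamma_J=\D_J\gamma$, part (i) follows.

The first inequality in (ii) is clear. For the second we use $0\le\gamma\le1$:
\[
\gamma\le2Q_j\gamma Q_j+2(1-Q_j)\gamma(1-Q_j)\le2\gamma_j+2\sum_{i>j}\Pi_i\le2\gamma_j+2\kappa^{-1}\Gamma_j.
\]

Finally, $B_1,h_2,\dots,h_{J-1}$ have mutually orthogonal ranges and norms at most $3\kappa$. So $0\le\Gamma_1-h_J\le3\kappa$, and this matrix has trace at most $n$. As $h_J$ is diagonal, \eqref{eq:L2} gives
\[
\|\rho^\circ[\Gamma_1]\|_{L^2}^2\le\Tr\big((\Gamma_1-h_J)^2\big)\le3\kappa n.\qedhere
\]
\end{proof}

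\begin{prop}[Bilinear estimate]\label{prop:bil}
Let $\gamma\in\Sn(n)$, and let $\theta,\theta'$ be disjoint caps. For $\alpha\ge24n$,
\[
|\{\min(\rho_\theta,\rho_{\theta'})>\alpha\}|\lesssim n^2\alpha^{-3}.
\]
\end{prop}

\begin{proof}
Replace $\gamma$ by $\gamma_\theta+\gamma_{\theta'}\in\Sn(n)$. Let $\omega$ be the smallest cap containing $\theta$ and $\theta'$, and let $i$ be its depth. Restrict to $\Sigma\cap\omega$, translate one of its points to the origin, and normalize by $(X,Y)\mapsto(3^{-i}X,3^{-2i}(Y-cX))$. The densities are unchanged, and the children of $\omega$ become the caps of depth $1$. So we may assume that $\theta=I$ and $\theta'=I'$ have depth $1$.

Apply Lemma \ref{lem:prune} with $\kappa=24n/\alpha\le1$, and put $G_j=\rho[\Gamma_j]$. By \eqref{eq:cond} and \eqref{eq:regular},
\[
G_j=\E_jG_1,\qquad G_j\le3G_{j+1},\qquad G_J=\Tr\gamma\le n.
\]
For $1\le j<J$, let
\[
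\Omega_j=\{G_j>2n\text{ and }G_i\le2n\text{ for all }i>j\}.
\]
These sets are disjoint, $\Omega_j\in\mathcal F_j$, and $G_j\le6n$ on $\Omega_j$. Doob's inequality and Lemma \ref{lem:prune}(iii) give
\begin{equation}\label{eq:Omega}
\sum_j|\Omega_j|\le n^{-2}\|G_1-\Tr\gamma\|_{L^2}^2\le\frac{3\kappa}n=\frac{72}\alpha.
\end{equation}

Write $r_j=\rho[(\gamma_j)_I]$ and $r_j'=\rho[(\gamma_j)_{I'}]$. Since $(\Gamma_j)_I\le\D_1\Gamma_j=\Gamma_j$, compressing Lemma \ref{lem:prune}(ii) to $I$ and to $I'$ gives
\begin{equation}\label{eq:split}
\rho_I\le2r_j+2\kappa^{-1}G_j,\qquad\rho_{I'}\le2r'_j+2\kappa^{-1}G_j.
\end{equation}
Outside $\bigcup_j\Omega_j$ we have $r_1\le G_1\le2n$. Hence $\rho_I\le8n/\kappa<\alpha$ there.

On $\Omega_j$, the last term in \eqref{eq:split} is at most $\alpha/2$. So $\min(\rho_I,\rho_{I'})>\alpha$ implies $r_jr_j'>\alpha^2/16$. By Lemma \ref{lem:trans} and $\D_j\gamma_j\le\Gamma_j$, we have $\E_j(r_jr_j')\le G_j^2$. Therefore
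\[
|\Omega_j\cap\{\min(\rho_I,\rho_{I'})>\alpha\}|\le\frac{16}{\alpha^2}\int_{\Omega_j}G_j^2\le\frac{576\,n^2}{\alpha^2}\,|\Omega_j|.
\]
Summing in $j$ and using \eqref{eq:Omega} completes the proof.
\end{proof}

\subsection{Chains of light caps}
For the fixed arc $\Sigma$, let $K$ be the least constant such that
\begin{equation}\label{eq:K}
\|\rho^\circ[\gamma]\|_{3,\infty}\le Kn^{2/3}\qquad\text{for all }n>0,\ \gamma\in\Sn(n).
\end{equation}
It is finite, because $|\rho^\circ[\gamma]|\le\#\Sigma\cdot\min(1,n)$. To bound $K$ independently of the depth $J$, we must control long sequences of caps branching off a single path. We use the following form of Littlewood--Paley theory.

\begin{lem}\label{lem:LP}
Let $X,Y'$ be rational linear forms, and let $(F_j)$ be finitely many trigonometric polynomials on $\T^2$. Suppose that one of the following holds for all $j$:
\begin{itemize}
\item[(a)] every frequency $\zeta$ of $F_j$ satisfies $\val(X(\zeta))=j$;
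\item[(b)] every frequency $\zeta$ of $F_j$ satisfies $X(\zeta)\ne0$ and $\val(Y'(\zeta)/X(\zeta))=j$.
\end{itemize}
Then $\|\sum_jF_j\|_{3,\infty}\lesssim\|(\sum_j|F_j|^2)^{1/2}\|_{3,\infty}$ with an absolute constant.
\end{lem}

\begin{proof}
Let $\Delta_k$ and $\Delta'_l$ be the Fourier projections onto $\{\val(X(\zeta))=k\}$ and $\{\val(Y'(\zeta))=l\}$. Each family consists of martingale differences, and the two families commute. By Burkholder's theorem \cite{Bur}, the operators $\sum_k\pm\Delta_k$ and $\sum_l\pm\Delta_l'$ are bounded on $L^r$ for $1<r<\infty$, uniformly in the signs.

Composing them and applying Khinchin's inequality in both sets of signs gives
\[
\Big\|\Big(\sum_{k,l}|\Delta_k\Delta'_lf|^2\Big)^{1/2}\Big\|_{L^r}\lesssim\|f\|_{L^r}.
\]
By duality, the reverse inequality holds when $X(\zeta)Y'(\zeta)\ne0$ for all frequencies $\zeta$ of $f$.

Let $T_j=\Delta_j$ in case (a), and $T_j=\sum_k\Delta_k\Delta'_{k+j}$ in case (b). By the above, $\sum_j\pm T_j$ is uniformly bounded on $L^r$ in both cases. By Khinchin's inequality and duality, the map $(F_j)\mapsto\sum_jT_jF_j$ is bounded from $L^r(\ell^2)$ to $L^r$. Real interpolation between $r=2$ and $r=4$ gives the claim.
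\end{proof}

A \emph{chain} is a finite family of caps of the form
\[
\theta_j=c+\iota\,3^j+3^{j+1}\OO,\qquad j\in\mathcal J\subset\{0,1,2,\dots\},
\]
where $c\in\OO$ and $\iota\in\{-1,1\}$ are fixed. Its members are disjoint. Any single cap of positive depth is a chain.

\begin{lem}\label{lem:chain}
Let $\gamma\in\Sn(n)$ and $0<\delta<1$. Let $E$ be the union of a chain $(\theta_j)$ with $n_{\theta_j}\le\delta n$ for all $j$. Then
\[
\|\rho_E^\circ\|_{3,\infty}\lesssim\big(\delta^{1/12}K+\delta^{-1/36}\big)n^{2/3}.
\]
\end{lem}

\begin{proof}
Put $E_j=\bigcup_{i>j}\theta_i=E\cap(c+3^{j+1}\OO)$. Then $\rho_E^\circ=F+\sum_j\pi_j$, where
\[
F=\sum_j\rho^\circ_{\theta_j},\qquad\pi_j(z)=2\operatorname{Re}\langle\gamma P_{E_j}v_z,P_{\theta_j}v_z\rangle.
\]

We first estimate $F$. It vanishes unless some $\theta_j$ contains two points of $\Sigma$. Let $j_*$ be the largest such index, choose $a_*\ne b_*$ in $\theta_{j_*}$, and put $c'=\mu(a_*,b_*)+3^{j_*}$. For distinct $a,b\in\theta_j$ we have $\val(\mu(a,b)-c')=j$. This follows from Lemma \ref{lem:geo}(iii) if $j<j_*$, and from Lemma \ref{lem:geo}(ii) if $j=j_*$.

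Thus Lemma \ref{lem:LP}(b) applies to $F_j=\rho^\circ_{\theta_j}$ with $Y'=Y-c'X$. Using the normability of $L^{3/2,\infty}$ and \eqref{eq:K}, we get
\begin{equation}\label{eq:F}
\|F\|_{3,\infty}\lesssim\Big(\sum_j\|\rho_{\theta_j}^\circ\|_{3,\infty}^2\Big)^{1/2}\le K\Big(\sum_jn_{\theta_j}^{4/3}\Big)^{1/2}\le\delta^{1/6}Kn^{2/3}.
\end{equation}

Next, the frequencies of $\pi_j$ satisfy $\val(X(\zeta))=j$. By Lemma \ref{lem:LP}(a), it remains to estimate $S=(\sum_j\pi_j^2)^{1/2}$. By \eqref{eq:L2}, we have $\|S\|_{L^2}^2\le n$.

Let $F^*=\sup_j|\E_j\rho_E^\circ|$. Doob's inequality, interpolation and \eqref{eq:K} give $\|F^*\|_{3,\infty}\lesssim Kn^{2/3}$. By Cauchy--Schwarz and \eqref{eq:cond},
\[
\pi_j^2\le4\rho_{\theta_j}\rho_{E_j},\qquad\sum_j\rho_{\theta_j}\le n+|F|,\qquad\rho_{E_j}\le\E_{j+1}\rho_E\le n+F^*.
\]
With $\eta=\delta^{1/12}$, it follows that
\[
S\le2(n+|F|)^{1/2}(n+F^*)^{1/2}\le2\eta^{-1}n+\eta^{-1}|F|+\eta F^*.
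\]
On the set $\{S>4n/\eta\}$ we therefore have $S\le2\eta^{-1}|F|+2\eta F^*$. By \eqref{eq:F}, this part of $S$ has weak $L^3$ norm $\lesssim\delta^{1/12}Kn^{2/3}$. On the complement,
\[
\int_{\{S\le4n/\eta\}}S^3\le\frac{4n}\eta\,\|S\|_{L^2}^2\le4\delta^{-1/12}n^2.
\]
Together with \eqref{eq:F}, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:arc}}
Let $0<\delta<\eps<1$ be absolute constants, to be chosen. It suffices to consider $\gamma\in\Sn(n)$ with $\Tr\gamma=n$. Write $\rho=\rho[\gamma]$ and $\rho^\circ=\rho^\circ[\gamma]$.

\emph{Step 1: sorting the caps.} Call a cap $\theta$ of depth at most $J$ \emph{heavy} if $n_\theta>\eps n$. The cap $\OO$ is heavy. Let $\mathcal H$ be the set of heavy caps of depth $J$. Let $\mathcal L$ be the set of caps of depth at most $J$ that are not heavy but have a heavy parent. Then $\mathcal H\cup\mathcal L$ is a partition of $\OO$. Put
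\[
\mathcal M=\mathcal H\cup\{\theta\in\mathcal L:n_\theta>\delta n\},\qquad\mathcal R=\mathcal L\setminus\mathcal M.
\]
Then $\#\mathcal M\le1/\delta$.

We claim that $\mathcal R$ splits into at most $3/\eps$ chains. The heavy caps that are minimal under inclusion are disjoint, so there are at most $1/\eps$ of them. Choose a point $c_\omega$ in each such cap $\omega$. Assign each $\theta\in\mathcal R$ to one $\omega$ contained in its parent. If that parent has depth $j$, then
\[
\theta=c_\omega+\iota\,3^j+3^{j+1}\OO,\qquad\iota\in\{-1,0,1\}.
\]
For fixed $\omega$, each of the values $\iota=\pm1$ gives a chain. At most one cap has $\iota=0$, since such a cap contains $c_\omega$. This proves the claim. Below, $E$ runs over the unions of these chains.

\emph{Step 2: the level sets.} Put $\Lambda=216\delta^{-2}$. For $\alpha\le\Lambda n$, Chebyshev's inequality and \eqref{eq:L2} give
\begin{equation}\label{eq:low}
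\alpha^3|\{|\rho^\circ|>\alpha\}|\le\alpha n\le\Lambda n^2.
\end{equation}
Now let $\alpha>\Lambda n$. Since $\rho^\circ\ge-n$, the inequality $|\rho^\circ|>\alpha$ implies $\rho>\alpha$. By \eqref{eq:tri},
\[
\rho^{1/2}\le\max_{\theta\in\mathcal M}\rho_\theta^{1/2}+\frac1\delta\max_{\substack{\theta,\theta'\in\mathcal M\\ \theta\ne\theta'}}\min(\rho_\theta,\rho_{\theta'})^{1/2}+\frac3\eps\max_E\rho_E^{1/2}.
\]
So at each point where $\rho>\alpha$, one of three alternatives holds.

(a) $\rho_\theta>\alpha/9$ for some $\theta\in\mathcal M$. Then $\rho_\theta^\circ>\alpha/18$. This is impossible for $\theta\in\mathcal H$, since $\gamma_\theta$ is then diagonal. By \eqref{eq:K}, these points have measure at most
\[
18^3K^3\alpha^{-3}\sum_{\theta\in\mathcal L}n_\theta^2\le18^3\eps K^3n^2\alpha^{-3}.
\]

(b) $\min(\rho_\theta,\rho_{\theta'})>\delta^2\alpha/9$ for two distinct caps in $\mathcal M$. Since $\delta^2\alpha/9\ge24n$, Proposition \ref{prop:bil} bounds the measure of these points by $C\delta^{-8}n^2\alpha^{-3}$.

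(c) $\rho_E>\eps^2\alpha/81$ for some $E$. This threshold exceeds $2n$, so $\rho_E^\circ>\eps^2\alpha/162$. By Lemma \ref{lem:chain}, these points have measure at most
\[
C\eps^{-7}\big(\delta^{1/4}K^3+\delta^{-1/12}\big)n^2\alpha^{-3}.
\]

\emph{Step 3: absorption.} Combining these bounds with \eqref{eq:low}, and taking the supremum over $\alpha$ and $\gamma$, we obtain
\[
K^3\le\big(18^3\eps+C\eps^{-7}\delta^{1/4}\big)K^3+C\eps^{-7}\delta^{-8}
\]
with $C$ absolute. Choose $\eps$, and then $\delta$, so that the coefficient in parentheses is at most $1/2$. Since $K$ is finite, it is bounded by an absolute constant. \qed

\section{Proof of the main theorems on the diagonal}\label{sec:main}

\subsection{Reduction principle}
As in \cite{JXZ}, we pass from a Lorentz estimate to strong estimates by real interpolation, with Bessel's inequality as one endpoint.

\begin{prop}\label{prop:red}
Let $\Sigma\subset\Z^2$ be finite. Suppose that $\|\rho^\circ[\gamma]\|_{L^2}\lesssim\|\gamma\|_{\mathfrak S^2}$ for all $\gamma$, and that $\|\rho^\circ[\gamma]\|_{3,\infty}\lesssim n^{2/3}$ for all $\gamma\in\Sn(n)$. Then \eqref{eq:weak} holds, and
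\begin{equation}\label{eq:two}
\Big\|\sum_j\nu_j(|u_j|^2-1)\Big\|_{L^p}\lesssim
\begin{cases}
\|\nu\|_{\ell^{p'}},&2\le p<3,\\[2pt]
(\#\Sigma)^{1-3/p}\,\|\nu\|_{\ell^{p/2}},&3<p\le\infty.
\end{cases}
\end{equation}
The constants depend only on $p$ and on the constants in the hypotheses.
\end{prop}

\begin{proof}
Fix the orthonormal system, and let $\mathcal T\nu=\sum_j\nu_j(|u_j|^2-1)$. To prove \eqref{eq:weak}, we may assume that $\nu$ is nonnegative and decreasing. Let $\Pi_n\in\Sn(n)$ be the projection onto the span of the coefficient vectors of $u_1,\dots,u_n$. Then $\mathcal T\nu=\sum_n(\nu_n-\nu_{n+1})\rho^\circ[\Pi_n]$. Since $L^{3,\infty}$ is normable,
\[
\|\mathcal T\nu\|_{3,\infty}\lesssim\sum_n(\nu_n-\nu_{n+1})n^{2/3}\lesssim\|\nu\|_{\ell^{3/2,1}}.
\]

By hypothesis, $\mathcal T$ maps $\ell^2$ to $L^2$. Bessel's inequality gives $\sum_j|u_j|^2\le\#\Sigma$, so $\mathcal T$ maps $\ell^\infty$ to $L^\infty$ with norm at most $2\,\#\Sigma$. Now apply real interpolation with second index $p$ \cite[Theorem 5.3.1]{BL}. For $2<p<3$ we get $\mathcal T:\ell^{p',p}\to L^p$. For $3<p<\infty$ we get $\mathcal T:\ell^{p/2,p}\to L^p$, with norm $\lesssim(\#\Sigma)^{1-3/p}$. Finally, $\ell^{p'}\subset\ell^{p',p}$ and $\ell^{p/2}\subset\ell^{p/2,p}$.
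\end{proof}

\subsection{Proof of Theorem \ref{thm:eig}}
We may assume that $\lambda\ge1$ and that $\mathcal C_\lambda$ is nonempty. We first show that $\mathcal C_\lambda$ is a union of at most four arcs.

If $3$ divides $|a|^2$, then $3$ divides both coordinates of $a$. Hence $\lambda=9^h\lambda_0$ with $3\nmid\lambda_0$, and $\mathcal C_\lambda=3^h\mathcal C_{\lambda_0}$. The congruence $|a|^2\equiv\lambda_0\pmod3$ has four solutions. So we can split $\mathcal C_\lambda$ into at most four nonempty sets $\Sigma_i$, according to the residue of $3^{-h}a$ modulo $3$.

Fix $a_0\in\Sigma_i$, and put
\[
X(a)=\frac{\det(a_0,a)}\lambda,\qquad Y(a)=\frac{a_0\cdot a}\lambda.
\]
On $\Sigma_i$ we have
\[
X^2+Y^2=1,\qquad X\in3\OO,\qquad Y\in1+3\OO.
\]
Thus $X$ determines $Y$ on $\Sigma_i$, so $X$ is injective there. Also
\[
\mu(a,b)=-\frac{X(a)+X(b)}{Y(a)+Y(b)}\in3\OO.
\]
Take the second divided difference of $X^2+Y^2=1$ with respect to $X$. By the Leibniz rule,
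\[
1+\mu(a,b)\mu(b,c)+\big(Y(a)+Y(c)\big)\frac{\mu(a,b)-\mu(b,c)}{X(a-c)}=0.
\]
The last quotient is therefore congruent to $-1/2\equiv1$ modulo $3\OO$. So $\Sigma_i$ is an arc.

We now check the hypotheses of Proposition \ref{prop:red}. A nonzero vector has at most two representations as a difference of points of a circle. Hence $\|\rho^\circ[\gamma]\|_{L^2}^2\le2\|\gamma\|_{\mathfrak S^2}^2$. For $\gamma\in\Sn(n)$ and $\alpha\le32n$, this gives $|\{|\rho^\circ[\gamma]|>\alpha\}|\le64n^2\alpha^{-3}$.

If $\alpha>32n$ and $|\rho^\circ[\gamma]|>\alpha$ at some point, then $\rho[\gamma]>\alpha$ there. By \eqref{eq:tri}, $\rho_{\Sigma_i}>\alpha/16$ for some $i$, and so $\rho_{\Sigma_i}^\circ>\alpha/32$. By Theorem \ref{thm:arc}, such points have measure $\lesssim n^2\alpha^{-3}$.

Proposition \ref{prop:red} now gives the estimates for systems. The bounds for one eigenfunction follow by taking a system with a single element. \qed

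\subsection{Proof of Theorem \ref{thm:sch}}
Since $\mathcal P_N$ is an arc, \eqref{eq:L2} and Theorem \ref{thm:arc} allow us to apply Proposition \ref{prop:red}. This gives \eqref{eq:weak} and \eqref{eq:two}, with $\#\Sigma=2N+1$.

An orthonormal system in $L^2_{\mathcal P_N}$ has at most $2N+1$ elements, so
\[
\|\nu\|_{\ell^r}\lesssim N^{\max(0,\,1/r-1/\beta)}\|\nu\|_{\ell^\beta}.
\]
Combined with \eqref{eq:two}, this proves \eqref{eq:loc} under \eqref{eq:range} for all $p\ge2$ with $p\ne3$. For $p<2$ we use $\|\cdot\|_{L^p}\le\|\cdot\|_{L^2}$.

Let $p=3$ and $\beta>3/2$. Choose $p_0<3<p_1$ so close to $3$ that $\beta\ge\max(p_0',p_1/2)$. Then \eqref{eq:loc} holds at $p_i$ with $\sigma=1-1/p_i-1/\beta$. H\"older's inequality gives it at $p=3$ with $\sigma=2/3-1/\beta$.

If $p=3$, $\beta\le3/2$ and $\sigma>0$, apply the previous case with an exponent slightly larger than $3/2$. The necessity of \eqref{eq:range} is proved in Appendix \ref{app:nec}. \qed

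\section{The non-sharp region}\label{sec:nonsharp}

In this section, matrices are finitely supported and indexed by $k\in\Z$, which we identify with the point $(k,k^2)$.

\subsection{A localized estimate}
We interpolate Theorem \ref{thm:arc} with Bessel's inequality and the conservation of mass. The latter two are the endpoints of the frequency-localized Lieb--Sobolev inequality.

\begin{prop}\label{prop:block}
Let $(p,q)$ be non-sharp admissible, $s=s(p,q)$ and $1\le N\le L$. Let $T$ be supported in $[-N,N]\times[-L,L]$ and have rank at most $n$. Then
\[
\|\rho^\circ[T]\|_{L^p_tL^q_x}\lesssim n^{\frac1p+\frac1q}\,N^{2s}\,(L/N)^{2s^2}\,\|T\|.
\]
\end{prop}

\begin{proof}
We may assume that $\|T\|=1$ and that the rank equals $n$, so that $n\le3N$. The singular value decomposition gives
\[
\rho[T]=\sum_{i\le n}s_i(T)\,U(t)f_i\,\overline{U(t)g_i},
\]
where $(f_i)$ and $(g_i)$ are orthonormal with frequencies in $[-N,N]$ and $[-L,L]$ respectively. Put $F=\rho^\circ[T]$ and $\rho_2=\sum_i|U(t)g_i|^2$. By Cauchy--Schwarz and Bessel's inequality,
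\[
|\rho[T]|^2\le3N\rho_2,\qquad\rho_2\le3L,\qquad|F|\le6\sqrt{NL}.
\]

Let $A_\alpha=\{|F|>\alpha\}$ and $h=\max(\alpha,\alpha^2/N)$. We claim that
\begin{equation}\label{eq:levels}
|A_\alpha|\lesssim n^2h^{-3},\qquad\sup_t|\{x:(x,t)\in A_\alpha\}|\lesssim nh^{-1}.
\end{equation}
The matrix $T$ is a combination, with unimodular coefficients, of four elements of $\Sn(n)$. So for $\alpha\le12N$ the claim follows from Theorem \ref{thm:arc} and from $\|F(\cdot,t)\|_{L^1}\le2n$.

For $\alpha>12N$, on $A_\alpha$ we have $|\rho[T]|>\alpha/2$, and hence $\rho_2>h/12\ge2n$. The claim then follows from Theorem \ref{thm:arc} applied to $\rho_2-n$, and from $\|\rho_2(\cdot,t)\|_{L^1}=n$.

Since $q\le p$, \eqref{eq:levels} gives
\[
\|\mathbf 1_{A_\alpha}\|_{L^p_tL^q_x}\lesssim(n/h)^{\frac1q-\frac1p}(n^2/h^3)^{\frac1p}=n^{\frac1p+\frac1q}h^{2s-1}.
\]
We integrate over $0<\alpha<6\sqrt{NL}$. As $s>0$ and $4s-2\le4s^2-1$,
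\[
\int_0^{6\sqrt{NL}}h^{2s-1}\,d\alpha\lesssim N^{2s}+N^{2s}\int_1^{6\sqrt{L/N}}y^{4s-2}\,dy\lesssim N^{2s}(L/N)^{2s^2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:nonsharp}}
We use the following standard summation inequality. If $1<r_-<r<r_+<\infty$, then
\begin{equation}\label{eq:sum}
\Big\|\sum_{i\in\Z}g_i\Big\|_{L^r}\lesssim\Big(\sum_i\max_\pm\big(2^{i(1/r-1/r_\pm)}\|g_i\|_{L^{r_\pm}}\big)^r\Big)^{1/r}.
\end{equation}
This is the discrete $J$-method description of $(L^{r_-},L^{r_+})_{\vartheta,r}=L^r$; see \cite[Sections 3.2, 3.3 and 5.3]{BL}.

Let $\langle D\rangle$ be the Fourier multiplier $(1+k^2)^{1/2}$, which defines the $H^s$ norm. The functions $\langle D\rangle^sf_j$ are orthonormal in $L^2$. By frequency truncation and Fatou's lemma, it suffices to prove
\begin{equation}\label{eq:goal}
\|\rho^\circ[\langle D\rangle^{-s}\gamma\langle D\rangle^{-s}]\|_{L^p_tL^q_x}\lesssim\|\gamma\|_{\mathfrak S^\beta}
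\end{equation}
for finitely supported $\gamma$. The series in \eqref{eq:global} then converges in norm.

Let $P_1$ project onto $\{|k|\le1\}$, and let $P_N$ project onto $\{N/2<|k|\le N\}$ for $N=2,4,\dots$. Fix $m\ge0$ and put $T_N=P_N\gamma P_{2^mN}$. We shall bound the contribution of $\sum_NT_N$ to \eqref{eq:goal} by $2^{-\eta m}\|\gamma\|_{\mathfrak S^\beta}$, where $\eta=s(1-2s)/2>0$. This is enough, because the remaining blocks are handled by taking adjoints.

For $n=1,2,4,\dots$, let $T_{N,n}$ be the part of the singular value decomposition of $T_N$ with indices in $[n,2n)$. It has rank at most $n$ and norm $s_n(T_N)$. The left singular vectors of all the $T_N$ together form an orthonormal family, and so do the right ones. Hence, by \cite[Proposition 2.6]{Sim},
\begin{equation}\label{eq:pinch}
\sum_{N,n}n\,s_n(T_N)^\beta\le2\sum_N\|T_N\|_{\mathfrak S^\beta}^\beta\le2\|\gamma\|_{\mathfrak S^\beta}^\beta.
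\end{equation}
Put
\[
F_{N,n}=\rho^\circ[\langle D\rangle^{-s}T_{N,n}\langle D\rangle^{-s}],\qquad c_{N,n}=n^{1/\beta(p,q)}s_n(T_N).
\]
Let $(\tilde p,\tilde q)$ be non-sharp admissible and so close to $(p,q)$ that $2s(\tilde p,\tilde q)^2-s\le-\eta$. Then Proposition \ref{prop:block} gives
\begin{equation}\label{eq:piece}
\|F_{N,n}\|_{L^{\tilde p}_tL^{\tilde q}_x}\lesssim2^{-\eta m}c_{N,n}\Big(\frac n{N^2}\Big)^{\frac1{\tilde p}-\frac1p}\Big(\frac nN\Big)^{\frac1{\tilde q}-\frac1q}.
\end{equation}

(I) Let $q<p$ and $\beta=\beta(p,q)$. Choose $p_-<p<p_+$ and $q_-<q<q_+$ so that \eqref{eq:piece} applies to all four pairs. Label the pieces by $(i,j)$, where $2^i=n/N^2$ and $2^j=n/N$. These two integers determine $N$ and $n$. Put
\[
g_{ij}(t)=\sum_\pm2^{j(1/q-1/q_\pm)}\|F_{ij}(\cdot,t)\|_{L^{q_\pm}}.
\]
We apply \eqref{eq:sum} in $x$, then Minkowski's inequality, and then \eqref{eq:sum} in $t$ together with \eqref{eq:piece}. This yields
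\[
\Big\|\sum_{i,j}F_{ij}\Big\|_{L^p_tL^q_x}\lesssim\Big(\sum_j\Big\|\sum_ig_{ij}\Big\|_{L^p}^q\Big)^{1/q}\lesssim2^{-\eta m}\Big(\sum_j\Big(\sum_ic_{ij}^p\Big)^{q/p}\Big)^{1/q}.
\]
Since $\beta<q<p$, the last expression is at most $2^{-\eta m}\|c\|_{\ell^\beta}$. By \eqref{eq:pinch}, $\|c\|_{\ell^\beta}\lesssim\|\gamma\|_{\mathfrak S^\beta}$. Smaller values of $\beta$ follow by inclusion.

(II) Let $q=p$ and $\beta<p/2$. Use \eqref{eq:piece} with $\tilde p=\tilde q=p_\pm$. For fixed $n$, apply \eqref{eq:sum} on $\T^2$ with $2^i=n^2/N^3$. By \eqref{eq:pinch},
\[
\Big\|\sum_NF_{N,n}\Big\|_{L^p}\lesssim2^{-\eta m}\Big(\sum_Nc_{N,n}^p\Big)^{1/p}\lesssim2^{-\eta m}\,n^{\frac2p-\frac1\beta}\,\|\gamma\|_{\mathfrak S^\beta}.
\]
This is summable over dyadic $n$. The negative statements are proved in Appendix \ref{app:nec}. \qed

\appendix
\section{Necessary conditions}\label{app:nec}

We write $e_k(x)=e(kx)$.

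\subsection{One function}
Testing \eqref{eq:loc} on $f=2^{-1/2}(e_0+e_1)$ gives $\sigma\ge0$.

Next let $f=N^{-1/2}\sum_{k=1}^Ne_k$. For large $N$, we have $|U(t)f|^2-1\gtrsim N$ when $|x|\le1/(100N)$ and $|t|\le1/(100N^2)$. Hence $\sigma\ge1-3/p$.

For the same $f$, Bourgain \cite{Bou93b} showed that $\|U(t)f\|_{L^6(\T^2)}^6\gtrsim\log N$. This excludes $(p,\sigma)=(3,0)$.

\subsection{Systems}
For signs $\iota_k$, the functions
\[
f_k=2^{-1/2}(e_{2k}+\iota_ke_{2k+1}),\qquad1\le k\le N,
\]
are orthonormal, have frequencies in $[0,3N]$, and satisfy
\[
|U(t)f_k|^2-1=\iota_k\cos2\pi(x+(4k+1)t).
\]
We take all coefficients $\nu_k$ equal to $1$.

By Khinchin's inequality, some choice of signs makes the $L^1$ norm of the sum $\gtrsim N^{1/2}$. So \eqref{eq:loc} requires $\sigma\ge\frac12-\frac1\beta$.

If all signs are positive, every term is at least $1/2$ on the set $|x|\le1/100$, $|t|\le1/(100N)$. The sum then has $L^p_tL^q_x$ norm $\gtrsim N^{1-1/p}$ for every $q$. So \eqref{eq:loc} requires $\sigma\ge1-\frac1p-\frac1\beta$. This completes the proof that \eqref{eq:range} is necessary.

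Finally, keep the positive signs and consider the functions $\langle D\rangle^{-s}f_k$, which are orthonormal in $H^s(\T)$. Each cosine is now multiplied by a positive factor $\gtrsim N^{-2s}$. Thus \eqref{eq:global} implies $N^{1-1/p-2s}\lesssim N^{1/\beta}$. For $s=s(p,q)$, this means $\beta\le\beta(p,q)$.

\begin{thebibliography}{DFGGL}

\bibitem[BL]{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation Spaces: An Introduction}, Springer, 1976.

\bibitem[BHLNS]{BHLNS} N. Bez, Y. Hong, S. Lee, S. Nakamura and Y. Sawano, \emph{On the Strichartz estimates for orthonormal systems of initial data with regularity}, Adv. Math. 354 (2019).

\bibitem[BLN]{BLN} N. Bez, S. Lee and S. Nakamura, \emph{Strichartz estimates for orthonormal families of initial data and weighted oscillatory integral estimates}, Forum Math. Sigma 9 (2021).

\bibitem[BB]{BB} E. Bombieri and J. Bourgain, \emph{A problem on sums of two squares}, Int. Math. Res. Not. (2015), 3343--3407.

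\bibitem[Bo1]{Bou93a} J. Bourgain, \emph{Eigenfunction bounds for the Laplacian on the $n$-torus}, Int. Math. Res. Not. (1993), 61--66.

\bibitem[Bo2]{Bou93b} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem[BG]{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem[Bu]{Bur} D. L. Burkholder, \emph{Martingale transforms}, Ann. Math. Statist. 37 (1966), 1494--1504.

\bibitem[Co]{Coo} R. Cooke, \emph{A Cantor--Lebesgue theorem in two dimensions}, Proc. Amer. Math. Soc. 30 (1971), 547--550.

\bibitem[Cu]{Cuc} I. Cuculescu, \emph{Martingales on von Neumann algebras}, J. Multivariate Anal. 1 (1971), 17--27.

\bibitem[CDW]{CDW} A. Cushman, C. Demeter and S. Wu, \emph{Near optimal three-fold additive energy bound for points on convex curves}, preprint, 2026.

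\bibitem[DFGGL]{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem[FLLS]{FLLS} R. L. Frank, M. Lewin, E. H. Lieb and R. Seiringer, \emph{Strichartz inequality for orthonormal functions}, J. Eur. Math. Soc. 16 (2014), 1507--1526.

\bibitem[FS]{FS} R. L. Frank and J. Sabin, \emph{Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates}, Amer. J. Math. 139 (2017), 1649--1691.

\bibitem[GLY]{GLY} S. Guo, Z. K. Li and P.-L. Yung, \emph{Improved discrete restriction for the parabola}, Math. Res. Lett. 30 (2023).

\bibitem[GMW]{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. 26 (2024).

\bibitem[HR]{HR} S. Hadama and A. Rout, \emph{Applications of renormalisation to orthonormal Strichartz estimates and the NLS system on the circle}, preprint, 2026.

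\bibitem[JXZ]{JXZ} H. Ji, L. Xu and A. Zhang, \emph{Strichartz estimates for orthonormal systems on compact manifolds: the non-sharp region}, arXiv:2605.09336.

\bibitem[KKW]{KKW} M. Krishnapur, P. Kurlberg and I. Wigman, \emph{Nodal length fluctuations for arithmetic random waves}, Ann. of Math. 177 (2013), 699--737.

\bibitem[Li]{Lieb} E. H. Lieb, \emph{An $L^p$ bound for the Riesz and Bessel potentials of orthonormal functions}, J. Funct. Anal. 51 (1983), 159--165.

\bibitem[Na]{Nak} S. Nakamura, \emph{The orthonormal Strichartz inequality on torus}, Trans. Amer. Math. Soc. 373 (2020), 1455--1476.

\bibitem[Pa]{Par} J. Parcet, \emph{Pseudo-localization of singular integrals and noncommutative Calder\'on--Zygmund theory}, J. Funct. Anal. 256 (2009), 509--593.

\bibitem[Si]{Sim} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem[WZZ]{WZZ} X. Wang, A. Zhang and C. Zhang, \emph{Strichartz estimates for orthonormal systems on compact manifolds}, preprint, 2025.

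\bibitem[Zy]{Zyg} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974), 189--201.

\end{thebibliography}

\end{document}
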